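# Eden clusters in three dimensions have a positive growth exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that radial Eden clusters on the cubic lattice roughen at least as a power law. There is $\beta_0>0$ such that, for every large $N$, the arrival time at some site within distance $N$ of the seed has standard deviation at least $N^{\beta_0}$. Nothing is assumed about the limit shape or the existence of exponents. Power-law roughening in three dimensions has been observed in simulations, but to our knowledge these fluctuations had not even been proved to be unbounded.

&nbsp;

Interfaces that advance by local random growth are expected to be described at large scales by the Kardar–Parisi–Zhang (KPZ) equation [1],
$$\partial_t h=\nu\nabla^2h+\frac{\lambda}{2}(\nabla h)^2+\xi ,$$
where $\xi$ is a white noise. Their width should then increase as $t^\beta$. Alves and Ferreira [2] simulated off-lattice radial Eden clusters in $d=3$ and found agreement with the KPZ value $\beta\approx0.24$ [3], against an earlier estimate $\beta\approx0.1$ [4]. Later simulations refined the exponents and height distributions of this class [5].

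The rigorous picture is much weaker. In $d=2$ the variance of the arrival time diverges at least logarithmically [6, 7], and Newman and Piza [7] obtained a power law in directions where the limit shape is curved. A power law is also known for isotropic planar models, by an argument that needs planarity [8]. In $d=3$ the best lower bound on the variance that we know of is a constant [9], and divergence is listed as an open problem in [10]. The divergence results of Zhang and Nakajima [11], of at most logarithmic order, concern other quantities: the largest deviation of the whole cluster from a fixed shape, and the correction to the mean. In the opposite direction, the variance at distance $N$ is $O(N/\log N)$ on the lattice [12] and $O(N^{1-\varepsilon})$ for isotropic continuum metrics [8, 13].

We study the lattice Eden D rule of Ref. [2], in continuous time and from a single seed at the origin of $\mathbb Z^3$. Every edge joining an occupied site to an empty one fills the empty site at rate one. Equivalently [10], the edges carry independent exponential weights $\omega_e$ of mean one, and $x$ is occupied at time
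$$T(0,x)=\min_{\pi:0\to x}\omega(\pi),\qquad \omega(\pi)=\sum_{e\in\pi}\omega_e .$$
The minimizing path, or geodesic, is almost surely unique. So that the anisotropy of the mean shape is not counted as roughness, we measure the width by
$$w(N)=\max_{|x|\le N}\sqrt{\operatorname{Var}T(0,x)},$$
where $|\cdot|$ is the Euclidean norm.

**Theorem.** *There is $\beta_0>0$ such that $w(N)\ge N^{\beta_0}$ for all sufficiently large $N$.*

The idea is as follows. If $w$ is small, the law of the weights ahead of a typical point of a geodesic has small entropy relative to the original law. Yet slabs ahead of such a point are often crossed with no delay relative to the asymptotic speed. We exaggerate this cheap change of law until slabs are crossed well ahead of time. The cluster cannot beat its asymptotic speed by waiting for these shortcuts, so its typical delay must at least double when the scale is multiplied by a fixed constant. Iteration gives a power law.

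We use three published results. Write $g(x)=\mathbb E\,T(0,x)$.

- The shape theorem [10]: there is a norm $\mu\le g$ such that, almost surely, $T(0,x)/\mu(x)\to1$ as $|x|\to\infty$.
- Alexander's bound [14]: $g(x)\le\mu(x)+C|x|^{1/2}\log|x|$ for $|x|\ge2$.
- Prékopa's theorem [15]: marginals of log-concave functions are log-concave.

Put $m=\min_{|u|=1}\mu(u)>0$. The letters $c,C$ denote positive absolute constants that may change from line to line.

We begin with slab crossings. Fix a unit vector $u$; no constant will depend on it. The *height* of a site $x$ is $u\cdot x$. The height of an edge $e$ is that of a lowest endpoint, denoted $x_e$. Along a suitable coordinate direction, each step gains height at least $1/2$.

Let $\mathcal F_r$ be generated by the weights of the edges with height in $[0,r)$. For an integer $j\ge1$, let $F_j$ be the least weight of a path from $0$ to height at least $j$ that uses only edges with height in $[0,j)$. Its endpoint $z_j$ has height in $[j,j+1)$. Define the delay $X_j$, its typical size $a_j$, and a counting function by
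$$X_j=F_j-mj,\qquad \mathbb P(X_j\ge a_j)=e^{-2},\qquad \mathcal N(s)=\#\{j\ge1:a_j<s\}.$$
The law of $X_j$ has no atoms, so $a_j$ exists.

**Lemma 1.** *Let $\pi$ be a random path from $0$ to a site $z$, with $u\cdot z$ bounded and at least $1$. Suppose that, for each $x$, the event $\{z=x\}$ and the value of $\omega(\pi)$ on it are determined by the weights with height in $[0,u\cdot x)$ and by independent auxiliary variables. Then*
$$\mathbb E[\omega(\pi)-m\,u\cdot z]\ge0 .$$
*Moreover, $a_j>0$ and $\mathbb EX_j^+\le2a_j$ for every $j$.*

*Proof.* Repeat the construction from $z$, then from the new endpoint, and so on. Each repetition uses fresh weights, so the pairs (weight, displacement) are independent and identically distributed. The first claim follows from the law of large numbers and the shape theorem, since $\mu(x)\ge m\,u\cdot x$. In particular $\mathbb EX_j\ge0$.

The variable $F_j$ is a decreasing limit of concave functions of finitely many weights. By Prékopa's theorem, $\Lambda(s)=-\log\mathbb P(X_j\ge s)$ is convex. Since $\Lambda(X_j)$ is exponential with mean one, Jensen's inequality gives $\Lambda(0)\le\Lambda(\mathbb EX_j)\le1$. As $\Lambda(a_j)=2$, we get $a_j>0$ and $\Lambda(s)\ge1+s/a_j$ for $s\ge a_j$. Integrating the tail gives $\mathbb EX_j^+\le2a_j$. ∎

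A *trial* of depth $j$ and gain $s>0$ is a search for a shortcut that may be abandoned early. It consists of a stopping time $1\le\tau\le j$ for the filtration $\mathcal F_r\vee\sigma(U)$, where $U$ is an independent uniform variable on $[0,1]$, and a success event $A\in\mathcal F_j\vee\sigma(U)$. We require $\mathbb P(A)>0$ and $A\subset\{\tau=j,\ X_j\le-s\}$.

**Lemma 2.** *For every trial, $\mathcal N(s/20)\le4\,\mathbb E\tau/\mathbb P(A)$.*

*Proof.* Let $\ell=\lceil\mathbb E\tau/\mathbb P(A)\rceil$, so that $\ell\ge j$. Suppose that $2\ell+1$ integers $i$ have $a_i<s/20$. Let $I$ consist of the smallest $\ell$ of them, and let $i_*$ be the largest. Then $i_*\ge\max I+j+1$.

For each $i\in I$, independently with probability $q=1/(4\ell\,\mathbb P(A))\le1$, launch a copy of the trial from $z_i$ with its own variable $U$. Call $i$ *free* if every trial launched at some $i'<i$ has failed with stopping time less than $i-i'$. This event is determined by $\mathcal F_i$ and the earlier auxiliary variables. Its complement has probability at most
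$$q\,\mathbb E\tau+q\ell\,\mathbb P(A)\le\tfrac12 .$$
Let $W_i$ be the event that $i$ is free and that a trial is launched at $i$ and succeeds. These events are disjoint, and
$$\mathbb P(W_i\mid\mathcal F_i)\le\frac1{4\ell},\qquad \sum_{i\in I}\mathbb P(W_i)\ge\frac18 .$$

On $W_i$, follow the optimal path to $z_i$ and then the shortcut. If no $W_i$ occurs, follow the optimal path to $z_{i_*}$. All trials use only edges of height less than $i_*$, so Lemma 1 applies to this path. It gives
$$0\le\frac1{4\ell}\sum_{i\in I}\mathbb EX_i^+-\frac s8+\mathbb EX_{i_*}^+<\frac s{40}-\frac s8+\frac s{10}=0 ,$$
a contradiction. Hence $\mathcal N(s/20)\le2\ell\le4\,\mathbb E\tau/\mathbb P(A)$. ∎

The simplest trial has $\tau=j$ and $A=\{X_j\le-mj/2\}$. It succeeds if a straight path of at most $2j$ edges has all its weights below $m/4$, so $\mathbb P(A)\ge e^{-Cj}$. Lemma 2 therefore provides $c_0\in(0,1)$ such that
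$$\mathcal N(c_0k)\le2^{k/4}\quad\text{for all large }k. \tag{1}$$

The next lemma builds much better trials. Extrapolating a perturbation of the weights is suggested by Ehrhard's inequality for Gaussian measures [16], and perturbative couplings are a known route to fluctuation bounds [17]. Fix
$$\eta=2^{-10},\qquad\delta=10^{-6}c_0 .$$
Let $\mathbb Q=f\,\mathbb P$ be a probability measure whose density $f$ depends on finitely many weights. Define
$$L_l=\mathbb E[f\mid\mathcal F_{2^l-1}],\qquad R_k=\{L_k\le e^{\delta(k-l)}L_l\ \text{ for all }0\le l\le k\}.$$
Note that $L_0=1$.

**Lemma 3.** *There is an absolute constant $K$ such that, if $k\ge K$, $j<2^k$, $a_j\ge c_0k$ and*
$$\mathbb Q(\{X_j\le2\}\cap R_k)>\eta, \tag{2}$$
*then $\mathcal N(2a_j)\le K2^k$.*

*Proof.* Restricting the crossing path to a large ball, choose a subevent $G$ of the event in (2) that depends on finitely many weights and has $\mathbb Q(G)\ge\eta$. Set
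$$\hat f=0.99\,\frac{L_k1_G}{\mathbb Q(G)}+0.01,\qquad \hat L_l=\mathbb E[\hat f\mid\mathcal F_{2^l-1}].$$
For $l\le k$ we have $\hat f\le\eta^{-1}e^{\delta(k-l)}(0.99L_l+0.01)$. Thus $\hat f$ is a density bounded above and away from zero, and
$$\mathbb E[\hat f^2/\hat L_l]\le\eta^{-1}e^{\delta(k-l)} . \tag{3}$$

Order by height the finitely many edges on which $\hat f$ depends. Starting from $\omega$ with law $\mathbb P$, construct $\omega^*$ with law $\hat f\,\mathbb P$ by successive conditional quantile transforms, leaving the other weights unchanged. Then
$$\omega_e^*=\int_0^{\omega_e}v_e(t)\,dt ,$$
where the function $v_e$ depends only on the preceding weights and is bounded above and away from zero. For any family $v$ with these two properties, put
$$\mathcal E_l(v)=\prod_e v_e(\omega_e)\exp\Big(-\int_0^{\omega_e}(v_e-1)\Big),$$
with the product over those of our edges that have height at least $2^l-1$. Each factor has conditional mean one, so $\mathbb E\,\mathcal E_l(v)=1$. For the quantile transforms, a change of variables gives $1/\mathcal E_l(v)=(\hat f/\hat L_l)(\omega^*)$. Hence $\mathbb E[1/\mathcal E_l(v)]$ equals the left side of (3).

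We now magnify the perturbation by the factor $M=42$. Define
$$\tilde v_e=\begin{cases}1+M(v_e-1)&\text{where }|v_e-1|\le1/(2M),\\ 1&\text{elsewhere,}\end{cases}\qquad \tilde\omega_e=\int_0^{\omega_e}\tilde v_e .$$
Since $1/2\le\tilde v_e\le3/2$, the map $\omega\mapsto\tilde\omega$ is a triangular bijection. Let $\tilde{\mathbb Q}$ be the law of $\tilde\omega$, and $\tilde L_l$ its density on $\mathcal F_{2^l-1}$. As before, $(\tilde L_k/\tilde L_l)(\tilde\omega)=1/\mathcal E_l(\tilde v)$.

Let $D_l=\sum_e\int_0^{\omega_e}(\sqrt{v_e}-1)^2$, summed over the same edges as the product. The definitions give
$$e^{D_l}=\frac{\mathcal E_l(\sqrt v)^2}{\mathcal E_l(v)},$$
$$\frac1{\mathcal E_l(\tilde v)}=\mathcal E_l(1/\tilde v)\exp\Big(\sum_e\int_0^{\omega_e}\frac{(\tilde v_e-1)^2}{\tilde v_e}\Big)\le\mathcal E_l(1/\tilde v)\,e^{10M^2D_l}.$$
Apply Markov's inequality and sum over $l$. With probability at least $0.99$, for every $l\le k$, each of $\mathcal E_l(\sqrt v)$, $1/\mathcal E_l(v)$ and $\mathcal E_l(1/\tilde v)$ is at most $Ce^{\delta(k-l)}$ times its mean. On this event,
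$$D_l\le4\delta(k-l)+C,\qquad \frac{\tilde L_k}{\tilde L_l}(\tilde\omega)\le Ce^{(40M^2+1)\delta(k-l)}\le K_12^{(k-l)/2}, \tag{4}$$
with $K_1$ an absolute constant.

Next we estimate the gain. Pointwise,
$$\tilde v_e\le1+M(v_e-1)+8M^2(\sqrt{v_e}-1)^2 .$$
The last term is needed only where $1-v_e>1/(2M)$, and there $M(1-v_e)\le2M^2(1-v_e)^2\le8M^2(1-\sqrt{v_e})^2$. Integrate this inequality and sum it along the path attaining $F_j(\omega^*)$. That path has $\omega$-weight at least $F_j(\omega)$, so
$$X_j(\tilde\omega)\le MX_j(\omega^*)-(M-1)X_j(\omega)+8M^2D_0 .$$
With probability at least $e^{-2}-0.02>0.1$, we have simultaneously $X_j(\omega)\ge a_j$, $X_j(\omega^*)\le2$ and (4). Then, for large $k$,
$$X_j(\tilde\omega)\le-41a_j+c_0k/2+C\le-40a_j .$$
Thus $\tilde{\mathbb Q}(\tilde G)\ge0.1$, where
$$\tilde G=\{X_j\le-40a_j,\ \ \tilde L_k\le K_12^{(k-l)/2}\tilde L_l\text{ for all }l\le k\}.$$

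Finally, we define a trial under $\mathbb P$. Stop at the first depth $2^l-1<j$ at which $\tilde L_l<2^{l/2}U$, and put $\tau=j$ if there is none. Let $A=\{\tau=j,\ X_j\le-40a_j\}$. Since $\mathbb E\tilde L_l=1$, we have $\mathbb P(\tau>2^l-1)\le2^{-l/2}$, and so $\mathbb E\tau\le3\cdot2^{k/2}$.

On $\tilde G$ the number $\tilde L_k/(K_12^{k/2})$ is at most $1$, and the trial succeeds whenever $U$ lies below it. Therefore
$$\mathbb P(A)\ge\frac{\mathbb E[\tilde L_k1_{\tilde G}]}{K_12^{k/2}}\ge\frac{0.1}{K_12^{k/2}} .$$
Lemma 2 gives $\mathcal N(2a_j)\le120K_12^k$. ∎

It remains to obtain a suitable $\mathbb Q$ from a geodesic. We need a form of the variance lower bounds of Wehr and Aizenman [18] and Newman and Piza [7]. Let $\gamma$ be the geodesic from $0$ to a site $y$. Let $t_e$ and $t'_e$ be the passage times from $0$ and from $y$, respectively, to the set of endpoints of $e$.

**Lemma 4.** *Let $Z_e\ge0$ be bounded random variables indexed by finitely many edges. Suppose that one of the following holds: (a) each $Z_e$ is a function of $t_e$; (b) each $Z_e$ is a function of $t'_e$; (c) each $Z_e$ depends only on edges strictly higher than $e$. Then*
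$$\mathbb E\sum_{e\in\gamma}Z_e\omega_e\le\Big(\operatorname{Var}T(0,y)\sum_e\mathbb EZ_e^2\Big)^{1/2}.$$

*Proof.* In all cases $Z_e$ does not depend on $\omega_e$. Since $\partial T(0,y)/\partial\omega_e=1_{e\in\gamma}$, integration by parts gives
$$\mathbb E[T(0,y)Z_e(\omega_e-1)]=\mathbb E[Z_e\omega_e1_{e\in\gamma}].$$
By Cauchy–Schwarz, it suffices to show that the centred variables $Z_e(\omega_e-1)$ are orthogonal.

In case (c), integrate first over the weight of a lower one of the two edges. In case (a), every path from $0$ that uses $e'$ has weight greater than $t_{e'}$. So the event $\{t_e\le t_{e'}\}$, and the values of $t_e,t_{e'}$ on it, do not depend on $\omega_{e'}$. Integrating over $\omega_{e'}$ shows that this event contributes zero. On $\{t_{e'}<t_e\}$, integrate over $\omega_e$ instead. Case (b) is symmetric. ∎

The endpoint $y$ will be a finite-size substitute for the direction of curvature used in [7]. Put $b(x)=g(x)-m|x|+1\ge1$. For large $N$, let $y$ minimize $b(x)/|x|^{3/4}$ over the sites with $0<|x|\le N$. From now on,
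$$n=|y|,\qquad u=y/n,\qquad\sigma=\max\{1,w(42N)\}.$$
Alexander's bound, applied near a direction minimizing $\mu$, gives $b(y)/n^{3/4}\le CN^{-1/4}\log N$. Hence $n\ge N^{1/4}$ and $b(y)\le n^{3/4}$. It is enough to bound $\sigma$ below by a power of $n$, so we may assume
$$\sigma\le n^\varepsilon, \tag{5}$$
where the small absolute constant $\varepsilon$ is chosen below.

Let $\kappa(x)=|x|+|y-x|-n$, and note that $\kappa(x)\ge|x|-u\cdot x$. The mean cost of a detour through $x$ is
$$\Delta(x)=g(x)+g(y-x)-g(y)=m\kappa(x)+b(x)+b(y-x)-b(y)-1 . \tag{6}$$
Call $x$ a *bulk* site if $n/4\le u\cdot x\le3n/4$ and $|x|\le40n$. Call $e$ a bulk edge if $x_e$ is a bulk site. Bulk sites satisfy
$$\Delta(x)+1\ge c\,[\kappa(x)+b(x)+b(y)] . \tag{7}$$
Indeed, if $|x|\le n$ and $|y-x|\le n$, the choice of $y$ gives
$$b(x)+b(y-x)\ge\big[(1/4)^{3/4}+(3/4)^{3/4}\big]b(y)\ge1.1\,b(y).$$
Otherwise $\kappa(x)\ge n/4$, so $m\kappa(x)\ge4b(y)$. In both cases (7) follows from (6).

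If $x$ is at distance $\rho$ from the line $\mathbb Ru$, then $\kappa(x)\ge\rho^2/(2|x|)$. For $s\ge1$, the bulk sites with $\Delta\le s$ therefore lie in a cylinder of length $n$ and radius $C\sqrt{ns}$. Because the dimension is three,
$$\#\{x\text{ bulk}:\Delta(x)\le s\}\le Cn^2s,\qquad\sum_{x\text{ bulk}:\ \Delta(x)\ge s}\Delta(x)^{-2}\le\frac{Cn^2}{s}. \tag{8}$$
The second bound follows from the first by dyadic summation.

Let $I\subset[n/4+1,3n/4]$ consist of $2^p$ consecutive integers, where $n/8<2^p\le n/4$. For $i\in I$, let $e_i$ be the edge by which $\gamma$ leaves $\{u\cdot x<i\}$ for the last time, and let $y_i$ be its upper endpoint. The $e_i$ are distinct, and every edge of $\gamma$ after $e_i$ is strictly higher than $e_i$. Put
$$S_i=T(0,y_i)-mi .$$

**Lemma 5.** *There are constants $c_1,C_1>0$ and a deterministic set $\mathcal T$ of at most $Cn^2\sigma^4$ edges with the following property. Call $i\in I$ good if $e_i\in\mathcal T$, $\omega_{e_i}\ge c_1$ and $|S_i|\le C_1\sigma^4$. On an event $\Omega$ of probability at least $0.97$, at least 99% of the indices are good. Moreover,*
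$$\mathcal N(C\sigma^4)\ge2^{p-1}. \tag{9}$$

*Proof.* A fixed self-avoiding path of $\ell$ edges has weight less than $\ell/20$ with probability at most $(e/20)^\ell$, and $6e/20<1$. For suitable constants $\ell_0$ and $c_1$, the following therefore hold on an event $\Omega_0$ of probability at least $0.98$:

1. $T(0,y)\le g(y)+10\sigma\le2n$.
2. For every $\ell\ge\ell_0$, each self-avoiding path of $\ell$ edges starting within distance $20\ell$ of $0$ has weight at least $\ell/20$. In particular $\gamma$ has at most $40n$ edges.
3. At most $10^{-4}n$ edges of $\gamma$ have weight less than $c_1$.

The first statement is Chebyshev's inequality. The third follows from a union bound over the at most $C^n$ pairs formed by a path from $0$ of at most $40n$ edges and a subset of its edges.

Since $g$ changes by at most $1$ along an edge, Chebyshev's inequality also gives
$$\mathbb P(|t_e-g(x_e)|\ge s)\le8\sigma^2/s^2\qquad(s\ge2,\ |x_e|\le40n), \tag{10}$$
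and the same bound for $t'_e-g(y-x_e)$.

Suppose that $\Omega_0$ holds, $e\in\gamma$ and $\Delta(x_e)\ge20\sigma$. As $t_e+t'_e\le g(y)+10\sigma$, one of $g(x_e)-t_e$ and $g(y-x_e)-t'_e$ is at least $\Delta(x_e)/4$. Take deterministic numbers $\alpha_e\ge0$ supported on edges with $|x_e|\le40n$ and $\Delta(x_e)\ge20\sigma$. Apply cases (a) and (b) of Lemma 4 to $\alpha_e$ times the indicators of these two deviations. By (10),
$$\mathbb E\Big[1_{\Omega_0}\sum_{e\in\gamma}\alpha_e\omega_e\Big]\le C\sigma^2\Big(\sum_e\frac{\alpha_e^2}{\Delta(x_e)^2}\Big)^{1/2}. \tag{11}$$

Let $\mathcal T$ be the set of bulk edges with $\Delta(x_e)<C_2\sigma^4$. By (8), $|\mathcal T|\le CC_2n^2\sigma^4$. Consider two kinds of exceptional edges of $\gamma$.

- Bulk edges outside $\mathcal T$. By (8) and (11), their expected total weight on $\Omega_0$ is at most $Cn/\sqrt{C_2}$.
- Edges of $\mathcal T$ with $|t_e-g(x_e)|\ge C_3\sigma^4$. By Lemma 4(a) and (10), their expected total weight is at most $Cn\sqrt{C_2}/C_3$.

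Choose $C_2$ and then $C_3$ large. By Markov's inequality, outside a part of $\Omega_0$ of probability at most $0.005$, at most $10^{-4}n$ exceptional edges have weight at least $c_1$. Also, on $\Omega_0$ at most $10^{-4}n$ edges of $\gamma$ have weight above $2\cdot10^4$.

So for all but $3\cdot10^{-4}n<0.01\cdot2^p$ indices, $e_i$ lies in $\mathcal T$, is not exceptional, and has weight in $[c_1,2\cdot10^4]$. For $e\in\mathcal T$, (7) gives
$$0\le g(x_e)-m\,u\cdot x_e\le b(x_e)+m\kappa(x_e)\le C\sigma^4 .$$
Since $S_i=t_{e_i}+\omega_{e_i}-mi$, these indices are good for a suitable $C_1$. In particular $\mathcal T$ is not empty, and (7) gives $b(y)\le C\sigma^4$.

We next show that $\gamma$ rarely goes far backwards. Let $r=C_4\sigma^4$ with $C_4$ large, and consider the region
$$u\cdot x\le|x|/2,\qquad r/2\le|x|\le40n .$$
There (6) gives $\Delta(x)\ge m|x|/4\ge20\sigma$. Take $\alpha_e=1/|x_e|$ when $x_e$ is in this region, and $\alpha_e=0$ otherwise. The right side of (11) is then at most $C\sigma^2/\sqrt r=C/\sqrt{C_4}$.

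Suppose that $\Omega_0$ holds and $\gamma$ visits a site $z$ of height at most $-r$. The $\lfloor|z|/10\rfloor$ edges preceding $z$ lie in the region, and property 2 gives $\sum_{e\in\gamma}\alpha_e\omega_e\ge c$. For large $C_4$ this has probability at most $0.005$. Let $\Omega$ be $\Omega_0$ with the two parts of probability at most $0.005$ removed.

To prove (9), note that the probability that $\Omega$ fails or $i$ is not good averages to at most $0.04$ over $I$. It is therefore at most $0.08$ for at least half of the indices. For such an $i$, go straight from $0$ to a site $z$ of height in $[r,r+1]$, and then follow the geodesic from $z$ to $z+y$. The straight part has weight at most $Cr$ with probability at least $0.99$. By translation invariance, with probability at least $0.91$ the whole path stays at nonnegative height and reaches height $i$ by time $mi+C\sigma^4$. Since $0.09<e^{-2}$, we get $a_i<C\sigma^4$. ∎

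*Proof of the theorem.* Sample $\omega$ conditionally on $\Omega$, choose a good index $i$ uniformly, and translate $x_{e_i}$ to the origin. Keep the weights of the edges of strictly positive height within distance $40n$ of the origin, and resample all the others independently. Let $\mathbb Q$ be the resulting law.

For a bounded function $\Phi\ge0$ of the kept weights, let $\Phi_e$ be its translate to $x_e$. Lemma 4(c) gives
$$\mathbb E_{\mathbb Q}\Phi\le\frac Cn\,\mathbb E\sum_{e\in\gamma\cap\mathcal T}\Phi_e\omega_e\le\frac{C\sigma}n\big(|\mathcal T|\,\mathbb E\Phi^2\big)^{1/2}\le C\sigma^3(\mathbb E\Phi^2)^{1/2}.$$
So $\mathbb Q$ has a density $f$, depending on finitely many weights, with $\mathbb Ef^2\le C\sigma^6$. By Jensen's inequality and (5), for large $n$,
$$H:=\mathbb E_{\mathbb Q}\log f\le\log\mathbb Ef^2\le C\varepsilon p .$$
We now verify (2) at most scales $k\le p$ by splitting entropy among dyadic scales, a device familiar from fractal geometry [19].

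First we consider $R_k$. The relative entropies $H_l=\mathbb E_{\mathbb Q}\log(L_l/L_{l-1})$ are nonnegative and sum to at most $H$. The negative part of $\log(L_l/L_{l-1})$ has $\mathbb Q$-mean at most $\mathbb E(L_{l-1}-L_l)^+$, which is at most $\sqrt{H_l}$ by Pinsker's inequality. Its positive part $Y_l$ therefore has $\mathbb Q$-mean at most $H_l+\sqrt{H_l}$.

If $R_k$ fails, then $Y_{l+1}+\dots+Y_k>\delta(k-l)$ for some $l<k$. Working down from the largest such $k\le p$, we can cover all of them by disjoint intervals $(l,k]$ with this property. Their number is thus at most $\delta^{-1}\sum_{l\le p}Y_l$, and
$$\sum_{k=1}^p\mathbb Q(R_k^c)\le\frac{H+\sqrt{pH}}{\delta}\le C\sqrt\varepsilon\,p . \tag{12}$$

Next we consider the delay. Fix $\omega\in\Omega$. Give each good index the label $\lfloor S_i\rfloor$ and every other index the label $*$, so that there are at most $C\sigma^4$ labels. Partition $I$ into dyadic blocks of length $2^k$. Let $d_k$ be the total variation distance between the empirical label distributions of the two halves of a block, averaged over the blocks.

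Take an index uniform in $I$. Given its block, revealing which half contains it lowers the conditional entropy of its label by at least $d_k^2/2$, by the inequalities of Pinsker and Jensen. These decrements telescope. Writing $\bar d_k=\mathbb E[d_k\mid\Omega]$, we obtain
$$\sum_{k=1}^p\bar d_k^{\,2}\le2\log(C\sigma^4)\le C\varepsilon p . \tag{13}$$

Choose $i$ and $i'$ independently and uniformly in the left and right halves of a block, and let $\theta$ be the fraction of good indices in the left half. If the halves had the same label distribution, then with probability at least $\theta^2/2$ both indices would be good and the label of $i'$ would not exceed that of $i$. In general we lose at most the total variation distance. The average of $\theta$ over the blocks exceeds $1/2$. Hence at least $(1/8-d_k)2^{p+k-2}$ pairs $(i,j)$ have $i$ good, $1\le j<2^k$ and $S_{i+j}\le S_i+1$.

For such a pair, if $i$ is the index chosen in the definition of $\mathbb Q$, the translated geodesic gives $X_j\le2$ whenever the resampled weight of $e_i$ is at most $1$. This has probability greater than $1/2$, so
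$$\sum_{1\le j<2^k}\mathbb Q(X_j\le2)\ge(1/8-\bar d_k)\,2^{k-3}. \tag{14}$$

Call $k$ *regular* if $\bar d_k\le1/16$ and $\mathbb Q(R_k^c)\le2^{-8}$. By (12) and (13), we can fix $\varepsilon$ so small that, for large $n$, at least $p/4$ of the integers in $[p/2,p]$ are regular. For regular $k$, (14) gives
$$\sum_{1\le j<2^k}\mathbb Q(\{X_j\le2\}\cap R_k)\ge2^{k-8}=4\eta2^k .$$
So at least $\eta2^k$ values of $j$ satisfy (2).

Fix an integer $k_0\ge1$ with $K2^{-k_0}<\eta$. Choose regular scales $k_1<\dots<k_J$ in $[p/2,p]$, with gaps at least $k_0$ and $J\ge p/(4k_0)$. We claim that
$$\mathcal N(2^{i-1}c_0p)<\eta2^{k_i},\qquad i=1,\dots,J. \tag{15}$$
For $i=1$ this follows from (1). If it holds for some $i<J$, then some $j<2^{k_i}$ satisfies both (2) and $a_j\ge2^{i-1}c_0p\ge c_0k_i$. Lemma 3 gives
$$\mathcal N(2^ic_0p)\le\mathcal N(2a_j)\le K2^{k_i}<\eta2^{k_{i+1}},$$
which completes the induction.

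Comparing (15) for $i=J$ with (9), we find
$$C\sigma^4>2^{J-1}c_0p\ge c\,n^{1/(4k_0)} .$$
Whether or not (5) holds, we therefore have $\sigma\ge\min\{n^\varepsilon,\,c\,n^{1/(16k_0)}\}$. Since $n\ge N^{1/4}$ and $w$ is nondecreasing, the theorem follows. ∎

In conclusion, the arrival-time fluctuations of radial Eden clusters in $\mathbb Z^3$ satisfy
$$\liminf_{N\to\infty}\frac{\log w(N)}{\log N}>0 .$$
This excludes a bounded width, the $\sqrt{\log N}$ width of the linear (Edwards–Wilkinson) theory in 2+1 dimensions, and any other growth slower than every power. The exponent provided by the proof is very small, and the value $\beta\approx0.24$ remains a numerical result. The theorem also does not locate the large variance in a prescribed direction, and it does not cover the off-lattice hard-sphere rule simulated in Ref. [2].
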